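\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex plus -1ex}{-2mm}{\normalfont\bfseries}}
\makeatother
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\A}{\mathcal A}
\newcommand{\oo}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\lc}{in}
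\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\centerline{\Large\textbf{A theorem of M. Haiman for finite Coxeter groups}}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The powers of the space of diagonally alternating polynomials for $S_n$ are free over the symmetric polynomials in one set of variables. We find all finite Coxeter groups for which the same is true. They are the groups with no factor of type $E_7$, $E_8$, $H_3$ or $H_4$; in particular, the theorem holds in types $E_6$ and $F_4$. For the other groups, no power beyond the first is free.
\end{abstract}

\section{Introduction}

\subsection{Main result.}
Let $W$ be a finite Coxeter group, acting by reflections on a complexified Euclidean space $\h$, with roots $\Phi\subset\h^*$ and sign character $\eps$. Let $W$ act diagonally on $S=\C[\h\times\h]=\C[\x,\y]$, and put $R=\C[\y]$. Let $A=S^\eps$ be the space of alternating polynomials, and $A^k$ the span of the products of $k$ elements of $A$.

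Every element of $A$ lies in each of the ideals $\p_\al=(\al(\x),\al(\y))$, $\al\in\Phi$. Hence $A^k$ is an $S^W$-submodule of
$$A^{(k)}:=\Big(\bigcap\nolimits_{\al\in\Phi}\p_\al^k\Big)^{\eps^k}.$$
The module $A=A^{(1)}$ is free over $R^W$, being a graded direct summand of $S$. For the higher powers we prove the following.

\begin{theorem}\label{main}
{\sf(i)} Suppose that $W$ has no irreducible factor of type $E_7$, $E_8$, $H_3$ or $H_4$. Then, for every $k\ge1$, the space $A^k$ is a free $R^W$-module, and $A^k=A^{(k)}$.

{\sf(ii)} If $W$ has such a factor, then $A^k$ is not free over $R^W$ for any $k\ge2$.
\end{theorem}

For $W=S_n$, the freeness in (i) is the theorem of Ginzburg's note \cite{Gi1}, a special case of Haiman's \cite[Proposition 3.8.1]{Ha1}. Most of our work goes into the types $E_6$ and $F_4$. We do not treat non-real reflection groups.

\subsection{Reminder on earlier work.}
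Ginzburg realizes $A^k$ as a space of semi-invariants on the scheme of almost commuting matrices. There is a similar scheme for wreath products, cf. \cite{Go}, but none is known for $E_6$ or $F_4$.

The question of extending Haiman's results to other Coxeter arrangements goes back to \cite{Ha2}. For Weyl groups, the \emph{symbolic} powers are understood through affine Springer fibers, by work of Kivinen \cite{Ki1} and of Gorsky, Kivinen and Oblomkov \cite{GKO}. The latter authors identify a trigonometric version of $\bigoplus_kA^{(k)}$ with a Coulomb branch algebra in the sense of \cite{BFN}. They point out that it is unclear whether this algebra is generated in degree one, and they prove this for $GL_n$. The corresponding statement for the ideal $SA$ already fails in type $B_3$, where $SA\ne\bigcap\p_\al$, see \cite{Ki2}. In another direction, Haiman's conjectures for more than two sets of variables are disproved in \cite{Er}.

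\begin{remark}
Kivinen \cite{Ki2} attaches to a Weyl group three analogues $X_{symb}\to X_{diag}\to X_{sgn}$ of the Hilbert scheme. They are built from $A^{(k)}$, $((\bigcap\p_\al)^k)^{\eps^k}$ and $A^k$. He proves that the first is normal and conjectures that the last two coincide. By Theorem \ref{main}, all three coincide if there is no factor $E_7$ or $E_8$.
\end{remark}

\subsection{Trigonometric interpretation of $A^{(k)}$.}\label{trig}
Let $\Phi$ be an irreducible crystallographic root system of rank $\ge3$, not of type $B_n$. No group is lost by the last condition, since $W(B_n)=W(C_n)$. Let $Q^\vee\subset P\subset\h_{\mathbb R}$ be the coroot and coweight lattices. Put
$$T=\operatorname{Spec}\C[P],\qquad\oo=R[P]=\C[T\times\h],\qquad\Delta=\prod\nolimits_{\al>0}\al\in R.$$
Each coroot is primitive in $P$, so the ideal $\q_\al=(\al,1-e^{\al^\vee})\subset\oo$ is prime. Define
$$\A_k:=\Delta^{-k}\Big(\bigcap\nolimits_\al\q_\al^k\Big)^{\eps^k}\subset\oo[\Delta^{-1}]^W.$$
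The algebra $\bigoplus\A_k$ is also graded by the degree in $\y$ and by $P/Q^\vee$.

We write $F=\sum F_\la e^\la$ and call $\{\la:F_\la\ne0\}$ the support of $F$. For $\nu\in P$, let $W_\nu$ be its stabilizer, $\Delta_\nu$ the product of the positive roots vanishing on $\nu$, and
$$\partial_\nu f=\sum_{w\in W_\nu}w(f/\Delta_\nu),\qquad\rho_{\nu,k}=\prod_{\al(\nu)>0}\al^{\min(k,\al(\nu))}.$$
The map $\partial_\nu:R\to R^{W_\nu}$ is onto. We write $\partial_W$ for $\partial_0$. Suppose that $F\in\A_k$ is supported on $W\nu\cup\{\la:|\la|<|\nu|\}$. Then we call $\lc_\nu F:=\rho_{\nu,k}F_\nu$ its \emph{leading coefficient}. For a subspace $U\subset\A_k$, let $\lc_\nu U$ be the space of leading coefficients of such elements of $U$.

Our main tool is part (iii) of the next proposition, in which $[ab<0]$ is $1$ if $ab<0$ and $0$ otherwise.

\begin{proposition}\label{key}
{\sf(i)} If no point of the support of $F\in\A_k$ is longer than $\nu$, then $\rho_{\nu,k}F_\nu\in R^{W_\nu}$.

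{\sf(ii)} Every element of $R^{W_\nu}$ is the leading coefficient of an element of $\A_k$ supported in the convex hull $\conv(W\nu)$.

{\sf(iii)} Let $j,k\ge1$ and $\nu=\la+\mu$ with $\la,\mu\in P$. For a root $\al$ write $a=\al(\la)$, $b=\al(\mu)$. Assume one of the following:
\begin{enumerate}
\item[\rm(a)] $ab\ge0$ for all roots;
\item[\rm(b)] $j=1$, and $|b|=1$ for all roots with $ab<0$;
\item[\rm(c)] $j=k=1$.
\end{enumerate}
Then $\lc_\nu(\A_j\A_k)$ contains the ideal $\partial_\nu(ER)$ of $R^{W_\nu}$, where
$$E=\prod_{\al(\nu)>0}\al^{c_\al},\qquad c_\al=\min(j+k,a+b)-\min(j,|a|)-\min(k,|b|)+[ab<0]\ \ge0.$$
\end{proposition}

By Poincar\'e duality in the coinvariant algebra $R/R^{W_\nu}_+R$, the ideal in (iii) is the unit ideal exactly when $E$ is nonzero in that algebra.

\begin{remark}
Parts (i) and (ii) are in substance the description of the Bruhat filtration in \cite{BFN,GKO}. We reprove them because we need non-symmetric elements with controlled support. Our construction uses the operators of Kostant and Kumar \cite{KK}, and is modelled on Webster's description of Coulomb branches by paths \cite{We}. Leading terms were used in type $A$ in \cite{GKO} and by Cavey \cite{Ca}.
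\end{remark}

\section{Proof of Proposition \ref{key}}

\subsection{Poles.}
Let $\ord_\al$ be the $\q_\al$-adic valuation, and put
$$\LL=\{F\in\oo[\Delta^{-1}]:\ord_\al F\ge0\text{ for all }\al\}.$$
The \emph{pole order} of $F$ along $\al$ is the largest order of a pole of a coefficient $F_\la$ on the hyperplane $\al=0$. Thus $\A_k$ consists of the $W$-invariant elements of $\LL$ all of whose pole orders are $\le k$.

\begin{lemma}\label{pole}
Let $F\in\LL$. If the support of $F$ meets the line $\nu+\Z\al^\vee$ within $d+1$ consecutive points, then $F_\nu$ has a pole of order $\le d$ along $\al$.
\end{lemma}

\begin{proof}
The ideal $\q_\al$ is homogeneous for the grading by $P/\Z\al^\vee$. So the part $F'$ of $F$ on this line has $\ord_\al F'\ge0$. Let $n$ be its pole order along $\al$. The restriction of $e^{-\nu}\al^nF'$ to $\al=0$ is a nonzero Laurent polynomial in $e^{\al^\vee}$, divisible by $(1-e^{\al^\vee})^n$. Hence $n\le d$.
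\end{proof}

In the situation of (i), the support meets $\nu+\Z\al^\vee$ within the segment from $\nu$ to $s_\al\nu$. So the lemma applies with $d=|\al(\nu)|$, and (i) follows.

\subsection{A family of modules.}
The affine Weyl group $W_{\rm aff}=W\ltimes Q^\vee$ acts on $\LL$ by $w(fe^\la)=\bar w(f)e^{w\la}$, where $\bar w$ is the linear part. A \emph{wall} is a hyperplane $H=\{\al=n\}$, $n\in\Z$. Put $\partial_H=\al^{-1}(1-s_H)$. Since $s_H$ acts on $\q_\al^i/\q_\al^{i+1}$ by $(-1)^i$, we have $\ord_\al(F-s_HF)\ge1$ for $F\in\LL$. So $\partial_H$ preserves $\LL$.

For $p\in\h_{\mathbb R}$ and real $s\ge0$, let $N_\al=N_\al(p,s)$ be the number of integers $n$ with $|\al(p)-n|<s$. If $N_\al$ is odd, let $H_\al$ be the wall given by the middle one of these integers. Let $M(p,s)$ be the set of $F\in\LL$ such that, for every $\al$,
\begin{quote}
$F$ has pole order $\le\lceil N_\al/2\rceil$ along $\al$, and so does $\partial_{H_\al}F$ if $N_\al$ is odd.
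\end{quote}
By the twisted Leibniz rule, the condition at $\al$ survives multiplication by any rational function of $\y$ without a pole along $\al$. Also $wM(p,s)=M(wp,s)$ for $w\in W_{\rm aff}$. The following three facts are immediate; the third uses $\partial_H^2=0$.
\begin{enumerate}
\item If $(p,s)$ moves so that one interval gains an integer, the old module is contained in the new one.
\item If $(p,s)$ moves so that the interval for $\al$ loses an integer, multiplication by $\al$ maps the old module into the new one.
\item If $p\in H$ and $s>0$, then $\partial_H$ preserves $M(p,s)$.
\end{enumerate}

We have $M(p,0)=\oo$. For $p$ close to $0$ and an integer $k\ge1$, we claim that
\begin{equation}\label{end}
M(p,k-\tfrac12)=M(0,k-\tfrac12)=R\A_k.
\end{equation}
Indeed, all $N_\al$ equal $2k-1$, and the $W$-invariants of this module form $\A_k$. By fact 3 the module is stable under $\partial_W$, which is a composite of operators $\partial_H$ with $0\in H$. Finally $F=\sum f_i\,\partial_W(f_i^*F)$ for dual bases $f_i,f_i^*$ of $R$ over $R^W$. In particular, $e^\la\in R\A_1$ for all $\la$.

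\subsection{Paths.}
\begin{lemma}\label{path}
Let $\mu\in P$ and $k\ge1$, and let $p$ be close to $0$ and on no wall. There is an element $g=g(\mu,k,p)\in R\A_k$, supported in $\conv(W\mu)$, with
$$g_\mu=\pm\rho_{\mu,k}^{-1}\prod_{\al(\mu)>0,\ \al(p)>0}\al$$
and with the following property. Suppose that every wall strictly separating $\mu$ from $p$ also strictly separates $\mu$ from a point $z$. Then $|\mu'-z|<|\mu-z|$ for all $\mu'\ne\mu$ in the support of $g$.
\end{lemma}

\begin{proof}
Take $p_0$ on the segment from $\mu$ to $p$, very close to $\mu$, and let $\mathfrak a$ be its alcove. Move along the segment from $(p_0,0)$ to $(p,k-\frac12)$. After a small perturbation of the endpoints, the events below happen one at a time. Start with $e^\mu$. Apply $\partial_H$ whenever the point crosses a wall $H$, and multiply by $\al$ whenever the interval for $\al$ loses an integer. By facts 1--3 and \eqref{end}, the result $g$ lies in $R\A_k$.

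Let $H_1,\dots,H_n$ be the walls crossed, in order. They are the walls strictly separating $\mu$ from $p$. Expanding each $\partial_{H_i}$, we write $g$ as a sum of terms at the points $u\mu$, where $u=s_{H_{i_r}}\cdots s_{H_{i_1}}$ and $i_1<\dots<i_r$.

For the empty product the coefficient is as stated. Indeed, a root with $b=\al(\mu)>0$ contributes $b$ walls, or $b-1$ if $\al(p)>0$, and its interval loses $\max(b-k,0)$ integers. A root with $b=0$ contributes nothing.

Now let $r\ge1$. Let $p'$ be a point on no wall, separated from $\mu$ by all the $H_i$. Our gallery extends to a minimal gallery from $\mathfrak a$ to $p'$. By the subword property of the Bruhat order, $u\mathfrak a$ is obtained from $\mathfrak a$ by a nonempty chain of reflections, each in a wall separating the current alcove from $p'$. Each reflection either fixes the current image of $\mu$ or moves it closer to $p'$.

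First take $p'=p$. The first reflection is in some $H_i$, so it moves $\mu$; hence $u\mu\ne\mu$. Each step moves a point $\mu'$ within a segment $[\mu',s_\al\mu']$, so $u\mu\in\conv(W\mu)$.

Next take $p'$ very close to $z+\varepsilon(\mu-z)$, with $\varepsilon>0$ small. No step increases the distance to $z$. The first step that moves $\mu$ decreases it, because no wall through $z$ strictly separates $\mu$ from $p'$.
\end{proof}

\subsection{}
For $\la\in P$, put $g_1=g(\la,j,p)$ with $p$ very close to $\varepsilon\la$. Its coefficient at $\la$ is $\pm\rho_{\la,j}^{-1}\prod_{\al(\la)>0}\al$. Taking $z=0$ shows that the other points of its support are shorter than $\la$. For $f\in R$, the element $\partial_W(fg_1)\in\A_j$ therefore has leading coefficient $\pm\partial_\la f$. This proves (ii).

For (iii), we keep this $g_1$ in case (a), and take $g_1=e^\la$ in cases (b) and (c). The formula for its coefficient at $\la$ remains valid. We need $g_2\in R\A_k$ such that
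\begin{equation}\label{g2}
(g_2)_\mu=\pm\rho_{\mu,k}^{-1}\prod_{b>0,\ a\le0}\al,\qquad|\la+\mu'|<|\nu|\ \text{ for all other $\mu'$ in its support.}
\end{equation}

In cases (a) and (b), take $g_2=g(\mu,k,p)$ with $p$ very close to $-\varepsilon\la+\varepsilon^2\mu$, and $z=-\la$. For a root with $b>0$, the walls $\al=n$ strictly separating $\mu$ from $p$ have $n\ge0$ if $a>0$, and $n\ge1$ if $a=0$. If $a<0$ there are none, as $b=1$. So Lemma \ref{path} gives \eqref{g2}.

In case (c), choose positive roots so that $-\la$ is dominant and $b\ge0$ for the positive roots with $a=0$. Write $\mu=w\mu^+$, with $\mu^+$ dominant and $w$ shortest. The inversions of $w^{-1}$ are the roots with $a<0$, $b<0$. Apply to $e^{\mu^+}$ the Demazure operator attached to $w$. The result $g_2$ lies in $R\A_1$ and is supported on $\{w'\mu^+:w'\le w\}$. Its coefficient at $\mu$ is the inverse of the product of the inversions, up to sign. Going down in the Bruhat order does not increase $(\la,w'\mu^+)$, and the first step down from $w$ decreases it. So \eqref{g2} holds again.

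In all cases, the coefficient of $g_1g_2$ at $\nu$ is $(g_1)_\la(g_2)_\mu$, and the rest of its support is shorter than $\nu$. In case (a) this uses the inequality $(\la',\mu')\le(\la,\mu)$ on $\conv(W\la)\times\conv(W\mu)$, which holds because $\la$ and $\mu$ lie in one closed chamber.

For $f\in R$, the element $\partial_W(fg_1g_2)$ lies in $\A_j\A_k$. Its leading coefficient is
$$\sum_{w\in W_\nu}w\big(f\,\rho_{\nu,j+k}\,(g_1)_\la(g_2)_\mu/\Delta\big).$$
In the factor multiplying $f$, a root with $\al(\nu)>0$ has exponent $c_\al$. A pair of opposite roots vanishing on $\nu$ has exponent $-1$, by (a), (b) or (c). So the leading coefficient is $\pm\partial_\nu(fE)$, which proves (iii).\qed

\section{Proof of Theorem \ref{main}(i)}

\subsection{Localization.}\label{loc}
Let $z$ be a point of $\h\times\h$ or of $T\times\h$. Its stabilizer $W_z$ is generated by reflections; for $T$ this is Steinberg's theorem \cite{St}, as $P$ is the weight lattice of $\Phi^\vee$. Identify the formal neighbourhood of $z$ with that of $0\in\h\times\h$ by translation and, for $T$, by the exponential map. Then $\p_\al$, resp.\ $\q_\al$, becomes $\p_\al$ if $s_\al\in W_z$, and the unit ideal otherwise.

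Therefore the completions of $A^{(k)}$, resp.\ $\Delta^k\A_k$, at the image of $z$ in the quotient by $W$ are the completions at $0$ of the modules $A^{(k)}$ for the group $W_z$. This identification respects products. It has the following consequences.

\begin{lemma}\label{local}
{\sf(i)} If $A^k=A^{(k)}$ for $W$, the same holds for its parabolic subgroups.

{\sf(ii)} If $A^k$ is free over $R^W$, then $A^k=A^{(k)}$.

{\sf(iii)} In the setting of \S\ref{trig}, the module $A^{(k)}$ is free over $R^W$.
\end{lemma}

\begin{proof}
Part (i) is clear. For groups of order $\le2$ one has $A^k=A^{(k)}$. So for any $W$ the two modules agree at all primes of $R^W$ of height $\le1$. In each $\x$-degree they are finite and torsion free over $R^W$. If the smaller one is free, they are equal. This proves (ii).

By Proposition \ref{key}(i),(ii), the $R^W$-module $\A_k$ has a filtration with free quotients $R^{W_\nu}$. So its completion at $(1,0)$ is flat over $R^W$. Hence the finite graded $S^W$-module $\operatorname{Tor}_1^{R^W}(A^{(k)},\C)$ has zero completion, and vanishes. This proves (iii).
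\end{proof}

For a product of groups, $A^k$ and $A^{(k)}$ are tensor products of the corresponding spaces. So we may assume that $W$ is irreducible and $\h^W=0$. The case of rank one is clear.

\subsection{Rank two.}
Let $W$ be dihedral of order $2n$. Choose coordinates in which the $\p_\al$ are the ideals $(x_1-\zeta x_2,\,y_1-\zeta y_2)$, $\zeta^n=1$. The polynomials
$$\delta=x_1y_2-x_2y_1,\qquad\beta_i=x_1^iy_1^{n-i}-x_2^iy_2^{n-i}\quad(0\le i\le n)$$
are alternating. The substitution $x_i=su_i$, $y_i=tu_i$ identifies $S/(\delta)$ with $\bigoplus_d\C[s,t]_d\otimes\C[u_1,u_2]_d$. It sends $\beta_i$ to $s^it^{n-i}(u_1^n-u_2^n)$.

Let $f\in\bigcap\p_\al^k$. Its image is divisible by $(u_1^n-u_2^n)^k$, so $f=f_1+\delta f_2$ with $f_1\in(\beta_0,\dots,\beta_n)^k$. Since $\delta$ has order one along each $\p_\al$, we have $f_2\in\bigcap\p_\al^{k-1}$. By induction $\bigcap\p_\al^k=SA^k$, and hence $A^{(k)}=A^k$.

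The module $S/\bigcap\p_\al^k$ embeds in $\bigoplus S/\p_\al^k$, so it has depth $\ge1$ over $R$. Therefore each $\x$-homogeneous piece of $\bigcap\p_\al^k$ has depth $2$ over $R$, and is free. Its direct summand $A^{(k)}$ is then free over $R^W$.

\subsection{Reduction to vertices of alcoves.}\label{vertices}
It remains to prove $A^k=A^{(k)}$ in types $A_n$, $C_n$, $D_n$, $E_6$, $F_4$, in the setting of \S\ref{trig}. We use induction on $|W|$ and then on the power. Thus we fix $l\ge2$, and assume the equality for proper reflection subgroups, and for $W$ in degrees $<l$.

By \S\ref{loc}, we have $\A_j\A_{l-j}=\A_1^l$ for $0<j<l$. Also, the module $\mathcal C=\A_l/\A_1^l$ is supported on $Z\times\{0\}$, where $Z=T^W=\operatorname{Hom}(P/Q^\vee,\C^\times)$. Each of its stalks is isomorphic to $C=A^{(l)}/A^l$. The group $Z$ acts on $\mathcal C$ by translations, and permutes the stalks simply transitively. So $\mathcal C$ is a multiple of the regular representation of $Z$, and \emph{every $P/Q^\vee$-graded piece of $\mathcal C$ has dimension $\dim C$}.

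Call $\nu$ \emph{good} if $\lc_\nu(\A_1^l)=R^{W_\nu}$. By Proposition \ref{key}(i) and induction on $|\nu|$, we obtain
\begin{equation}\label{coset}
\text{if all elements of one coset of $Q^\vee$ in $P$ are good, then $C=0$.}
\end{equation}

Let $\om_i$ be the fundamental coweights, numbered as in Bourbaki, and $m_i$ the coefficients of the highest root. Put $\om_0=0$, $m_0=1$. Choose a closed alcove containing $v:=\nu/l$. Its vertices are $v_i=w(\om_i/m_i)$ for some $w\in W_{\rm aff}$, and $m_iv_i\in\om_i+Q^\vee$. There are integers $n_i\ge0$ with
$$(\nu,l)=\sum n_i\,(m_iv_i,m_i).$$
If $\sum n_i\ge2$, we can split $(\nu,l)=(\la,j)+(\mu,k)$ with $\la/j$ and $\mu/k$ in this closed alcove. Then, for each root, $a/j$ and $b/k$ lie in a common interval $[n,n+1]$, $n\in\Z$. So $ab\ge0$ and $c_\al=0$, and $\nu$ is good.

Thus it suffices to consider
\begin{equation}\label{vertex}
v=v_i,\qquad l=m_i\ge2,\qquad\nu\in\om_i+Q^\vee.
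\end{equation}
In type $A_n$ this never happens. In types $C_n$ and $D_n$, in the usual coordinates, it forces $\nu\in\Z^n$. There we apply \eqref{coset} to the coset of $(\frac12,\dots,\frac12)$. This settles the classical types.

\subsection{Peaks.}\label{peaks}
Assume \eqref{vertex}. The diagram of the root system $\Phi_v=\{\al:\al(v)\in\Z\}$ is the extended Dynkin diagram with node $i$ removed. We shall apply Proposition \ref{key}(iii) with
$$j=1,\qquad k=l-1,\qquad\la=v+\xi\in P,\qquad\mu=kv-\xi.$$
Direct substitution gives the following rules.
\begin{itemize}
\item If $|\al(\xi)|<1$, then $a$ and $b/k$ lie in a common interval $[n,n+1]$. So $ab\ge0$, and $\al$ does not contribute to $E$.
\item If $|\al(\xi)|=1$ and $\al(v)=0$, then $(a,b)=\pm(1,-1)$.
\item If $|\al(\xi)|=1$ and $\al(v)>0$, then $ab\ge0$. Moreover $c_\al=1$ if $\al(v)=1$, and $c_\al=0$ otherwise.
\end{itemize}
For $l=2$, any $\xi$ is allowed by (c), and
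\begin{equation}\label{E2}
E=\prod\nolimits_{1\le\al(v)\le|\al(\xi)|}\al.
\end{equation}

Suppose that $\Phi_v$ has a component of type $A_{d-1}$ with an end node $i'$ such that $m_{i'}=1$. Write its roots as $\eps_r-\eps_s$, where $\eps_1+\dots+\eps_d=0$. Let $d_t$ be the number of $r$ with $\eps_r(v)=t$. Call $t$ a \emph{peak} if $d_t>d_{t-1}+d_{t+1}$.

\begin{lemma}\label{peak}
If such a component has a peak, then $\nu$ is good.
\end{lemma}

\begin{proof}
The vector $v_{i'}-v$ is the fundamental coweight of $\Phi_v$ for the node $i'$. All roots outside $\Phi_v$ have absolute value $<1$ on it. Let $\eps_r(v)=t$ be a peak, and let $\xi$ be the conjugate of this vector, under the Weyl group of $\Phi_v$, that singles out the index $r$. Then $v+\xi\in P$, condition (b) holds, and
$$E=\pm\prod\nolimits_{|\eps_s(v)-t|=1}(\eps_r-\eps_s).$$
In the coinvariant algebra of $W_\nu$ this equals $\pm\eps_r^{\,d_{t-1}+d_{t+1}}$. That is nonzero because the exponent is less than $d_t$.
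\end{proof}

We list the multisets without a peak. Split a multiset into maximal runs of consecutive values, and record the multiplicities in each run. Up to reversal, the runs without a peak of sizes $1,2,3,4,6$ are as follows. The parity is that of the sum of the entries, after a shift making them integers.
$$\begin{array}{c|l}
\text{size}&\text{multiplicities}\\\hline
1&\text{none}\\
2&(1,1),\ \text{odd}\\
3&(1,1,1)\\
4&(2,2),\ (1,2,1),\ (1^4),\ \text{all even}\\
6&(3,3),\ (1,3,2),\ (1,1,2,2),\ (1,2,2,1),\ (1,2,1,1,1),\ (1^6),\ \text{all odd}\\
6&(2,2,2),\ (1,1,2,1,1),\ \text{both even}
\end{array}$$

\subsection{Type $E_6$.}
We show that every $\nu\notin Q^\vee$ is good. If $l=3$, then $\nu\in\om_4+Q^\vee=Q^\vee$. So let $l=2$. Then $\Phi_v=A_1\times A_5$, and Lemma \ref{peak} applies to both components. The roots of $E_6$ are
$$\pm\theta,\qquad\eps_r-\eps_s,\qquad\pm\tfrac12\theta+\eps_r+\eps_s+\eps_u\qquad(r,s,u\text{ distinct}).$$
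Suppose that neither component has a peak. Then we may assume $\theta(v)=1$. Put $t_r=\eps_r(v)$. The roots of the third kind are half-integral on $v$, so $t_r+t_s+t_u\in\Z$. Hence $3t_1\in\Z$, and $\sum(t_r-t_1)=-6t_1$ is even.

By the table, the $t_r$ form two runs $(1,1,1)$, or one run $(2,2,2)$ or $(1,1,2,1,1)$. In each case they are symmetric about their mean, which is $0$. So all $2t_r$ are integers. Then $\nu$ is the sum of $\theta^\vee$ and an element of the coroot lattice of $A_5$, and $\nu\in Q^\vee$. By \eqref{coset}, we get $C=0$.

\subsection{Type $F_4$, degrees $4$ and $3$.}
Now $P=Q^\vee$, so no coset can be avoided. The roots are $\pm e_r\pm e_s$, $\pm e_r$ and $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$. The lattice $P$ consists of the integer vectors with even sum. Put $q=\sum e_r^2\in R^W$. We have
$$\om_1=(1,1,0,0),\quad\om_2=(2,1,1,0),\quad\om_3=(3,1,1,1),\quad\om_4=(2,0,0,0),$$
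and $(m_1,\dots,m_4)=(2,3,4,2)$.

Let $l=4$. Then $\Phi_v=A_3\times A_1$, and Lemma \ref{peak} applies to $A_3$. The forms $\eps_r+\eps_s$, $r\ne s$, are short roots outside $\Phi_v$. So $2\eps_1(v)\notin\Z$, and $\sum(\eps_r(v)-\eps_1(v))=-4\eps_1(v)$ is odd. By the table there is a peak. Thus $C=0$.

Let $l=3$. Then $\Phi_v=A_2\times A_2$, and the roots of $F_4$ can be written as
$$\eps_r-\eps_s,\quad\eta_r-\eta_s,\quad\pm(\eps_r-\eta_s),\quad\pm(\eps_r+2\eta_s),\qquad\textstyle\sum\eps_r=\sum\eta_r=0.$$
Lemma \ref{peak} applies to the long roots $\eps_r-\eps_s$. So we may assume that the $\eps_r(v)$ are $1,0,-1$. After a simultaneous change of sign, the numbers $t_s=\eta_s(v)$ lie in $\frac13+\Z$.

Choose $s$ with $|t_s|$ maximal, and suppose first that $t_s\ge\frac43$ or $t_s\le-\frac53$. Then $|t_s-t_r|\ge2$ for $r\ne s$. Define $\xi$ by $\eps_r(\xi)=0$ for all $r$, $\eta_s(\xi)=\frac23$, and $\eta_r(\xi)=-\frac13$ for $r\ne s$. The only roots with $|\al(\xi)|>1$ are $\pm(\eps_r+2\eta_s)$. For $\eps_r+2\eta_s$ we find $(a,b)=(n+1,2n-2)$, where $n=\eps_r(v)+2t_s+\frac13$ satisfies $|n|\ge2$. So (a) holds and $E=1$, and $\nu$ is good.

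Otherwise the $t_s$ are $\frac13,\frac13,-\frac23$, and $|\nu|^2=9(2+\frac43)=30$. The vectors of this length in $P$ form one orbit, so we may take
$$\nu=(5,2,1,0)=\om_1+\om_2+\om_4,\qquad R^{W_\nu}=\C[e_1,e_2,e_3,e_4^2].$$
The splittings $\om_2+(\om_1+\om_4)$ and $\om_1+(\om_2+\om_4)$, with $(j,k)=(1,2)$, satisfy (a). They give $E=e_2+e_3$ and $E=e_1-e_2$.

The derivation $fe^\la\mapsto(\la,\y)fe^\la$ commutes with $W$ and preserves each $\q_\al$. So it preserves $\A_1^3$, and it multiplies leading coefficients by $(\nu,\y)$. Since
$$R^{W_\nu}=\C[e_2+e_3,\ e_1-e_2,\ (\nu,\y),\ q],$$
the following lemma shows that $\nu$ is good. Hence $C=0$.

\begin{lemma}
For $\nu=(5,2,1,0)$, we have $1\in\lc_\nu(\A_1\A_2)$.
\end{lemma}

\begin{proof}
Put $u=(\om_2,\y)$ and $u'=(\om_3,\y)$. One checks that $2uu'=f+f'$, where
$$f=\tfrac12(e_2-e_3)^2+\tfrac32u^2-q\in R^{W_{\om_2}},\qquad f'=\tfrac14(e_1-e_2-e_3-e_4)^2+\tfrac34u'^2\in R^{W_{\om_3}}.$$
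Let $X(h)\in\A_1$ be the element supported on $W\om_2$ with leading coefficient $h$. Let $Y(h)\in\A_2$ be a homogeneous element supported in $\conv(W\om_3)$ with leading coefficient $h$. Put
$$F=2X(u)Y(u')-X(f)Y(1)-X(1)Y(f').$$
This element is supported in the convex hull of the orbit of $\om_2+\om_3=(5,2,2,1)$. Its coefficients at the vertices, of square length $34$, vanish. The vectors of square length $32$ are conjugate to $(4,4,0,0)$, which lies outside this hull because $e_1+e_2=8>7$ there. So $\lc_\nu F$ is defined.

The difference $\om_2+\om_3-\nu$ is the sum of the second and third simple coroots. Hence only three pairs of exponents contribute to $F_\nu$:
$$\big(\om_2,(3,1,0,0)\big),\qquad(s_2\om_2,s_3\om_3)=\big((2,1,0,1),(3,1,1,-1)\big),\qquad s_3(s_2\om_2,s_3\om_3).$$
Let $T_0$, $T_1$ and $s_3T_1$ be their contributions to $\lc_\nu F$. Here $s_3$ changes the sign of $e_4$. The relation $2uu'=f+f'$ gives
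$$2(s_2u)(s_3u')-s_2f-s_3f'=2(s_2u-u)(s_3u'-u')=4e_4(e_3-e_4).$$
Multiplying this by $\rho_{\nu,3}/(\rho_{s_2\om_2,1}\,\rho_{s_3\om_3,2})$, we obtain
$$T_1=\pm\,2\,\frac{(e_2+e_4)(e_1+e_2-e_3+e_4)}{e_4(e_3-e_4)}.$$
This has degree $0$, so the homogeneous polynomial $\lc_\nu F$ is a constant.

We evaluate it on the hyperplane $\beta=0$, where $\beta=e_2+e_3$. There $T_1+s_3T_1=\pm4$. The function $\rho_{\nu,3}$ is divisible by $\beta^3$, and the coefficients of $X(h)$ have at most simple poles. The coefficient of $Y(h)$ at $(3,1,0,0)$ also has at most a simple pole along $\beta$. This follows from Lemma \ref{pole}, since $(3,1,0,0)+\Z\beta^\vee$ has only two points of length $\le|\om_3|$. So $T_0$ vanishes on the hyperplane, and $\lc_\nu F=\pm4$.
\end{proof}

\subsection{Type $F_4$, degree $2$.}\label{deg2}
Here we use \eqref{E2}. There are two types of vertex.

\smallskip
\emph{The case $\Phi_v=A_1\times C_3$.} In suitable coordinates, the roots of $F_4$ are $\pm\theta$, the roots $\pm\eps_r\pm\eps_s$, $\pm2\eps_r$ of $C_3$, and
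$$\pm\tfrac12\theta\pm\eps_r,\qquad\pm\tfrac12\theta\pm\eps_1\pm\eps_2\pm\eps_3.$$
By Lemma \ref{peak} we may assume $\theta(v)=1$. Then the $t_r=\eps_r(v)$ are integers, and we may assume $t_1\ge t_2\ge t_3\ge0$.

Take $\theta(\xi)=0$ and $(\eps_r(\xi))=(\frac12,\frac12,\frac12)$. If $t=(1,1,0)$, take $(\frac12,-\frac12,\frac12)$ instead. The class of $E$ in the coinvariant algebra of $W_\nu$ is, up to sign:
$$\begin{array}{c|ccccc}
t&(1,0,0)&(2,0,0)&(1,1,0)&(n,1,0),\ n\ge2&\text{all others}\\\hline
E&\eps_2\eps_3(\eps_2+\eps_3)&\eps_2+\eps_3&2\eps_1\eps_3&\eps_3&1
\end{array}$$
In the first two columns the coinvariant algebra is $\C[\eps_2,\eps_3]/(\eps_2^2+\eps_3^2,\eps_2^2\eps_3^2)$. In the third it is $\C[\eps_1,\eps_3]/(\eps_1^2,\eps_3^2)$, and in the fourth it is $\C[\eps_3]/(\eps_3^2)$. So $E$ is always nonzero, and $\nu$ is good.

\smallskip
\emph{The case $\Phi_v=B_4$.} We may assume that $v\in\Z^4$ has odd sum and non-increasing, non-negative entries. Let $d_t$ be the number of entries equal to $t$. Take for $\xi$ a unit vector at an entry equal to $t$. The computation of Lemma \ref{peak} shows that $\nu$ is good in each of the cases
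$$t\ge2,\ \ d_t>d_{t-1}+d_{t+1};\qquad t=1,\ \ d_1>2d_0+1+d_2;\qquad t=0,\ \ d_0>d_1.$$

Suppose that none of these occurs. A run containing neither $0$ nor $1$ is then among those listed in \S\ref{peaks}. A run of size $\le2$ containing $0$ or $1$ has entries $(1)$, $(1,0)$ or $(2,1)$. If there is a single run and it contains $0$ or $1$, then there are eight vectors with odd sum, and six of them are good by the criterion above. Using parity, we are left with
$$v=(1,1,1,0)\qquad\text{and}\qquad v=(n+1,n,n-1,1),\quad n\ge2\text{ even}.$$
For $n\ge4$, the choice $\xi=(1,1,1,0)$ gives $E=1$.

For the two remaining vectors, put $U=\A_1^2+q\A_2$. We claim that $\lc_\nu U$ contains all invariants of positive degree.
\begin{itemize}
\item Let $v=(3,2,1,1)$. The choices $\xi=(1,0,0,0)$, $(0,0,1,0)$, $(1,1,1,0)$ give $E=e_1-e_2$, $e_3(e_2-e_3)$, $e_3(e_2-e_4)$. The corresponding ideals contain $e_1-e_2$, $e_2-e_3-e_4$ and $e_2$. Together with $q$, these generate $R_+^{W_\nu}$.
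\item Let $v=(1,1,1,0)$. The choice $\xi=(1,0,0,0)$ gives $E=e_1(e_1^2-e_4^2)$. Then $\partial_\nu(ER)$ contains $h_1$, $h_2-e_4^2$ and $h_3-e_4^2h_1$, where $h_r$ is the complete symmetric polynomial in $e_1,e_2,e_3$. Together with $q=2h_2-h_1^2+e_4^2$, these generate $R_+^{W_\nu}$.
\end{itemize}

So $\A_2/U$ is spanned by two homogeneous elements with leading coefficient $1$. After multiplication by $\Delta^2$, their $\y$-degrees are $\#\{\al:\al(\nu)\in\{0,1\}\}$, namely $5$ and $14$. Put $\m=S^W_+$. We conclude that $C/\m C$ is concentrated in the $\y$-degrees $5$ and $14$.

\subsection{}
The group $SL_2$ acts on $\h\times\h=\h\otimes\C^2$. It commutes with $W$ and preserves each $\p_\al$. A nontrivial irreducible representation of $SL_2$ occupies consecutive $\y$-degrees. Hence $C/\m C$ is spanned by $SL_2$-invariant elements of $A^{(2)}$ of bidegrees $(5,5)$ and $(14,14)$. By Nakayama's lemma, the next statement gives $C=0$ and completes the proof of Theorem \ref{main}(i).

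\begin{lemma}
In type $F_4$, every $SL_2$-invariant $f\in A^{(2)}$ of bidegree $(5,5)$ or $(14,14)$ lies in $A^2+\m A^{(2)}$.
\end{lemma}

\begin{proof}
The $SL_2$-invariants are polynomials in the minors $[rs]=x_ry_s-x_sy_r$. Put
$$p=([34]+[12],\,[42]+[13],\,[23]+[14]),\qquad p'=([34]-[12],\,[42]-[13],\,[23]-[14]).$$
The only relation is $\sum p_r^2=\sum p_r'^2$; denote this sum by $\kappa$. The rotation subgroup of $W$ acts on $(p,p')$ through the pairs of rotations of the cube that lie in the same coset of the tetrahedral group, see \cite[Ch.~4]{CS}. The reflection in $e_1$ interchanges $p$ and $p'$.

The tetrahedral invariants of $p$ are generated by $\kappa$ and
$$t=p_1p_2p_3,\qquad u=\sum p_r^4,\qquad\delta=\prod_{r<s}(p_r^2-p_s^2).$$
The other rotations of the cube fix $\kappa,u$ and change the signs of $t,\delta$. Define $t',u',\delta'$ in the same way from $p'$. Then $f$ is a combination of monomials in these seven functions with an even number of factors $t,t',\delta,\delta'$. There is no such monomial of degree $5$. In degree $14$, those not divisible by $\kappa$ are quadratic in $(u,u')$ and quadratic in $(t,t')$.

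Put $u_\pm=u\pm u'$ and $t_\pm=t\pm t'$. Averaging over $W$, we get $f=\kappa f_1+f_2$, where $f_1\in S^W$ and $f_2$ is a combination of
$$u_+^2t_\pm^2,\qquad u_-^2t_\pm^2,\qquad u_+u_-t_+t_-.$$
Both $u_-$ and $t_+t_-$ are alternating. So, after subtracting an element of $A^2$, we may assume
$$f=\kappa f_1+u_+^2(c_+t_+^2+c_-t_-^2),\qquad c_\pm\in\C.$$
On the zero set of $\p_{e_1}$, the vector $p$ is arbitrary and $p'=p$. As $f$ vanishes there and $\kappa$ does not divide $u^2t^2$, we get $c_+=0$. On the zero set of $\p_{e_3-e_4}$, the vector $p$ is arbitrary and $p'=-(p_1,p_3,p_2)$. So $c_-=0$ as well. Finally, $\kappa$ lies in no $\p_\al$. Hence $f_1\in A^{(2)}$ and $f\in\m A^{(2)}$.
\end{proof}

\section{Proof of Theorem \ref{main}(ii)}

\subsection{}
The group $H_3$ is parabolic in $H_4$, and $E_7$ is parabolic in $E_8$. By Lemma \ref{local}, it suffices to show that $A^k\ne A^{(k)}$ for $k\ge2$ in types $H_3$ and $E_7$.

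Let $b(\chi)$ be the least degree in which an irreducible character $\chi$ occurs in $R$. The least total degree of a nonzero element of $A$ is
$$d=\min\nolimits_\chi\big(b(\chi)+b(\chi\otimes\eps)\big).$$
The tables in \cite[Appendix C]{GP} give $d=7$ for $H_3$ and $d=23$ for $E_7$. We shall find a nonzero $f\in A^{(2)}$ of degree $2d-2$. If $0\ne g\in A$ has degree $d$, then $fg^{k-2}\in A^{(k)}$ has degree less than $kd$. So it is not in $A^k$.

\subsection{Type $H_3$.}
Let $v_1,\dots,v_6$ span the five-fold axes of the icosahedron, and put $f=\prod_r\det(v_r,\x,\y)$. Each mirror contains two of these axes, so $f\in\bigcap\p_\al^2$. The polynomial $f$ is semi-invariant and has degree $12$. It is invariant because $W$ is the product of $\{\pm1\}$ and a perfect group.

\subsection{Type $E_7$.}
Let $\Psi\subset\Phi$ be a parabolic subsystem of type $A_4+A_1$; it has $11$ positive roots. Put $\nu=\sum_{\al\in\Psi^+}\al^\vee$. This is the semisimple element of an $\mathfrak{sl}_2$-triple for the nilpotent orbit $A_4+A_1$, which has dimension $104$, see \cite[\S8.4]{CM}. Hence
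$$\#\{\al\in\Phi:\al(\nu)\in\{0,1\}\}=133-104-7=22.$$
By Proposition \ref{key}(ii), there is an element $F\in\Delta^2\A_2$, homogeneous of $\y$-degree $22$ and supported in $\conv(W\nu)$, whose coefficient $F_\nu$ is the product of these $22$ roots.

Choose $y_0\in\h$ on which exactly the roots of $\Psi$ vanish. Every root of $\Psi$ has absolute value $\ge2$ on $\nu$. So the specialization $F(y_0)\in\C[P]$ is nonzero. It is divisible by
$$D=\prod\nolimits_{\al\in\Psi^+}\big(e^{\al^\vee}-2+e^{-\al^\vee}\big),$$
whose support contains $\pm\nu$. Let $\gamma$ lie in the support of $F(y_0)/D$. Newton polytopes add under multiplication, so $|\gamma\pm\nu|\le|\nu|$, and hence $\gamma=0$. Thus $F(y_0)$ is a nonzero constant multiple of $D$. It vanishes at $1\in T$ to order exactly $22$.

Substitute $e^\la=\exp(\la,\x)$ in $F$. The component of $\x$-degree $22$ is a nonzero element of $A^{(2)}$ of total degree $44$, as required.\qed

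\begin{remark}
The subsystem $A_4+A_1$ was suggested by Ginzburg's exceptional principal nilpotent pair in $E_7$, see \cite{Gi2}.
\end{remark}

\end{document}
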